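# Soliton resolution along a density-one set of times for wave maps of arbitrary energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study wave maps from $\mathbb R^{1+2}$ with no symmetry or size assumption. For every closed target we prove that no energy concentrates on the null boundary at a finite-time singularity, and that a global solution is asymptotically a free wave near the light cone. For spheres, and more generally for homogeneous targets, we deduce soliton resolution along a set of times of density one. For maps into $\mathbb S^2$ with energy below $4\pi(|\deg|+2)$, resolution holds along every sequence of times. The main tool is a channel of energy inequality for large data, which we reduce to small data by Lorentz boosts.

## 1. Introduction

Let $M\subset\mathbb R^d$ be a closed Riemannian manifold with second fundamental form $\mathcal S$. A wave map solves $\Box\phi=-\mathcal S(\phi)(\partial^\alpha\phi,\partial_\alpha\phi)$. It is *classical* if it is smooth and its data equal $(\text{const},0)$ outside a compact set. We write $\partial=(\partial_t,\nabla)$, $\mathsf e=\frac12|\partial\phi|^2$ and $E(t;\Omega)=\int_\Omega\mathsf e(t)\,dx$. The total energy is $E(\phi)$.

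For $|v|<1$ put $g_v=I-v\otimes v$. A *soliton* of velocity $v$ is
$$Q(t,x)=H\big(g_v^{-1/2}(x-tv)\big),$$
where $H:\mathbb R^2\to M$ is a nonconstant harmonic map of finite energy. Its energy is $E(H)/\sqrt{1-|v|^2}$.

### Previous results

- Sterbenz and Tataru [ST1, ST2] showed that a solution which blows up or fails to scatter converges locally to a soliton, after rescaling along a sequence.
- For sphere targets, Grinis [G] showed that along one sequence of times all the energy *strictly inside* the light cone is carried by solitons. His decomposition has a further term concentrating on the null boundary. Its energy dispersion vanishes, but its energy is not controlled.
- Duyckaerts, Jia, Kenig and Merle [DJKM2] removed this term, and obtained resolution for all times, for finite-time blow-up into $\mathbb S^2$ with $E(\phi)<4\pi+\epsilon_0$. They used a channel of energy inequality for small data. They state the general case as an open question.

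Resolution at all energies is known under equivariance [C, JK, DKMM, JL]. Without symmetry it is known for the semilinear energy-critical wave equation, along a sequence of times [DJKM1], and along subsequences of prescribed times for global solutions in dimension three [CHS]. I know of no such result for wave maps of large energy without symmetry.

### New results

Let $\phi$ be a classical wave map with maximal forward interval $[0,T_+)$. If $T_+<\infty$, there are finitely many singular points $x^1,\dots,x^m$. Away from them $\partial\phi(t)$ converges smoothly as $t\uparrow T_+$ to some $\mathcal R\in L^2$.

**Theorem 1 (the null boundary).** *Let $M$ be any closed Riemannian manifold.*

*(a) If $T_+<\infty$, then*
$$\lim_{\gamma\uparrow1}\limsup_{t\uparrow T_+}\|\partial\phi(t)-\mathcal R\|_{L^2(\mathbb R^2\setminus\bigcup_iB(x^i,\gamma(T_+-t)))}=0 .$$

*(b) If $T_+=\infty$, there is an $\mathbb R^d$-valued free wave $V$ of finite energy such that $\mathcal R(t):=\partial V(t)$ satisfies*
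$$\lim_{\gamma\uparrow1}\limsup_{t\to\infty}\|\partial\phi(t)-\mathcal R(t)\|_{L^2(|x|>\gamma t)}=0 .$$

**Theorem 2 (soliton resolution).** *Suppose the isometry group of $M$ acts transitively, as for $M=\mathbb S^{d-1}$. There is a set $\mathcal G\subset[0,T_+)$ of Lebesgue density one at $T_+$ such that every sequence $t_n\to T_+$ in $\mathcal G$ has a subsequence along which*
$$\partial\phi(t_n)=\mathcal R(t_n)+\sum_{j}\frac1{\lambda_{j,n}}(\partial Q_j)\Big(0,\frac{\cdot-x_{j,n}}{\lambda_{j,n}}\Big)+o_{L^2(\mathbb R^2)}(1).$$
*The sum is finite, the $Q_j$ are solitons with velocities $v_j$, and*
$$\frac{\lambda_{i,n}}{\lambda_{j,n}}+\frac{\lambda_{j,n}}{\lambda_{i,n}}+\frac{|x_{i,n}-x_{j,n}|^2}{\lambda_{i,n}\lambda_{j,n}}\to\infty\qquad(i\ne j).\tag{1.1}$$
*If $T_+=\infty$, then $\lambda_{j,n}+|x_{j,n}-t_nv_j|=o(t_n)$. If $T_+<\infty$, then $\lambda_{j,n}+|x_{j,n}-x^{i(j)}+(T_+-t_n)v_j|=o(T_+-t_n)$ for some singular point $x^{i(j)}$.*

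*If $M=\mathbb S^2$ and $E(\phi)<4\pi(|\deg\phi|+2)$, one may take $\mathcal G=[0,T_+)$.*

In particular $E(\phi)=\frac12\|\mathcal R\|_2^2+\sum_jE(Q_j)$. The threshold in the last assertion appears in [CKLS] for equivariant maps of degree $0$ and $1$, and in [LO] for general maps of degree $0$. I do not prove that the solitons are independent of the subsequence, or that the exceptional times can always be removed.

To state the main estimate, put $r=|x|$, $\theta=x/r$, $u=t-r$ and
$$\mathsf q=|\nabla\phi+\theta\,\partial_t\phi|^2,\qquad \mathsf d=\mathsf q+\min(1,|u|)^2|\partial\phi|^2 .$$
The defect $\mathsf d$ measures the failure of $\phi$ to be a thin outgoing shell on $\{r=t\}$. The energy flux into the cone $\{u\ge a\}$ is
$$F_a[t_1,t_2]=\frac12\int_{t_1}^{t_2}\!\!\int_{r=t-a}\mathsf q\,ds\,dt=E(t_2;u>a)-E(t_1;u>a).$$

**Theorem 3 (channel of energy for large data).** *Given a closed $M$, $\mathcal E>0$, $0<a<b<1$ and $\eta>0$, there is $\delta>0$ with the following property. Let $\phi$ be a smooth wave map on $[1,T]\times\mathbb R^2$, with $T>1$ arbitrary, such that*
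$$\int_{1-b\le r\le4T}\mathsf e(1)\,dx\le\mathcal E,\qquad\int_{1-b\le r\le4T}\mathsf d(1)\,dx\le\delta .$$
*Then $F_a[1,T]\le\eta$.*

The use of such an inequality to exclude null concentration is due to [DJKM1, DJKM2]. The new point is the passage to large energy. We divide the shell into about $e^y$ arcs and view each from a frame moving in its direction with rapidity $y$. The redshift reduces the energy of each arc by a factor $e^{-y}$, so the small-data theory applies. Returning to the original frame costs a factor $e^y$, and the relative loss stays small.

## 2. Tools

### Quoted results

Let $P_k$ be the spatial Littlewood–Paley projections. Let $S[I]$ and $N[I]$ be the spaces of [Tao, Tat1, ST1] on a compact time interval $I$. All bounds below are uniform in $I$. The energy estimate is
$$\|\partial w\|_{L^\infty_tL^2_x(I)}\lesssim\|\partial w(t_0)\|_2+\|\Box w\|_{N[I]}\qquad(t_0\in I).\tag{2.1}$$

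**(A) Small energy and renormalization.** Classical data of sufficiently small energy $\epsilon^2$ have a global classical solution $\psi$. There are numbers $c_k$ with $\sum c_k^2\lesssim\epsilon^2$, and matrix functions $U_k$ on $I\times\mathbb R^2$, such that
$$\|\partial P_k\psi\|_{L^\infty L^2}\le c_k,\qquad\|U_k^{\top}U_k-\mathrm{Id}\|_\infty+2^{-k}\|\partial U_k\|_\infty\lesssim\epsilon,\qquad\|\Box(U_kP_k\psi)\|_{N[I]}\lesssim\epsilon c_k .$$
These are the estimates by which the small-energy theorem is proved. See [Tao] and [DJKM2] for spheres and [Tat1] for general $M$. They are reviewed in [Tat2, §§4.4–4.5].

**(B) Local theory** ([ST2, §1.1, Proposition 5.1 and §4]). There is $\epsilon_*=\epsilon_*(M)>0$ with the following properties.

1. If $\phi$ is classical on $[0,T)$ and $\lim_{t\uparrow T}E(t;B(x,T-t))<\epsilon_*$, then $\phi$ extends smoothly near $(T,x)$.
2. Let $\phi_n$ be smooth wave maps on a cylinder with energy less than $\epsilon_*$ on each time slice. If $X\phi_n\to0$ in $L^2$ for a smooth timelike field $X$, then a subsequence converges strongly in $H^1$ near the centre of the cylinder.
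3. A smooth wave map on $\{r<t\}$ with finite energy and $(t\partial_t+x\cdot\nabla)\phi=0$ is constant.

**(C) Energy dispersion** ([ST1, Theorem 1.3 and Proposition 3.9]). Let $\psi$ be classical on $[t_0,\infty)$, with energy at most $\mathcal E$ and $\sup_k\|P_k\psi\|_{L^\infty_{t,x}}\le\epsilon(\mathcal E)$. Then $\|P_k\psi\|_{S[I]}\lesssim c_k$ for any admissible frequency envelope $c_k$ of the data.

Such a $\psi$ scatters: $\|\partial(\psi-V)(t)\|_2\to0$ for some free wave $V$. To see this, take $c_k=C2^{-\sigma|k|}$ with $\sigma>0$ small, which is possible for classical data. Proposition 2.3 of [ST1] gives $\|P_k\mathcal S(\psi)\|_S\lesssim c_k$ and, for some $\delta_0>0$,
$$\|P_k(f_{k_1}\partial^\alpha f_{k_2}\partial_\alpha f_{k_3})\|_N\lesssim2^{-\delta_0(\max k_i-k)}\prod_i\|f_{k_i}\|_S$$
for functions $f_{k_i}$ of frequency $2^{k_i}$. The same bound holds without the first factor. Hence $\sum_k\sup_I\|P_k\Box\psi\|_{N[I]}<\infty$. For disjoint intervals $I_j\subset I$ one also has $\sum_j\|P_kG\|^2_{N[I_j]}\lesssim\|P_kG\|_{N[I]}^2$ [ST1, §5]. By (2.1), the Duhamel integral therefore converges in the energy space at each frequency, and the frequencies can be summed.

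**(D) Harmonic maps.** Weakly harmonic maps from surfaces are smooth [H]. A finite-energy harmonic map $\mathbb R^2\to M$ extends to $\mathbb S^2$, and the energies of the nonconstant ones have a positive lower bound [SU]. If $M$ is real analytic, the Łojasiewicz–Simon inequality [Si] shows that energy is locally constant on the set of harmonic maps in the separable space $C^3(\mathbb S^2,M)$. So only countably many energies occur. Homogeneous Riemannian manifolds are real analytic.

### The weighted energy inequality

Let $\mathbf T$ be the stress-energy tensor and $\mathsf p=-\partial_t\phi\cdot\nabla\phi$ the momentum density. Following [ST2, §3], put
$$\rho_h=\sqrt{(t+h)^2-r^2},\qquad X_h=\frac{(t+h)\partial_t+x\cdot\nabla}{\rho_h},\qquad w_h=\Big(\frac{t+h+r}{t+h-r}\Big)^{1/2},$$
$$\mathsf m_h=\mathbf T(\partial_t,X_h)=\frac{(t+h)\mathsf e-x\cdot\mathsf p}{\rho_h}=\frac{w_h}4\,\mathsf q+\frac1{4w_h}|\nabla\phi-\theta\,\partial_t\phi|^2 .$$
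The current $\mathbf T(\cdot,X_h)$ has divergence $|X_h\phi|^2/\rho_h$. Its flux density through $\{u=\text{const}\}$ lies between $0$ and $w_h\mathsf q/2$. So on $\{a_1\le u\le a_2\}$, where $-h<a_1<a_2\le\infty$,
$$\int\mathsf m_h(t_2)+\int_{t_1}^{t_2}\!\!\int\frac{|X_h\phi|^2}{\rho_h}\le\int\mathsf m_h(t_1)+\Big(\max_{u=a_1,\ t\le t_2}w_h\Big)F_{a_1}[t_1,t_2].\tag{2.2}$$

### Filling

**Lemma 2.1.** *Let $(f_n,g_n)$ be smooth data. Suppose that on a fixed annulus $\nabla f_n$ is bounded in $L^2$ and tends to $0$ in $L^1$. Then the open annulus contains concentric circles $C_n$ such that the data on either chosen side of $C_n$ can be replaced by data of energy $o(1)$. The resulting data are smooth, and are classical if the outer side is replaced.*

*Proof.* By Fubini, choose $C_n$ with $\int_{C_n}|\nabla f_n|^2\lesssim1$ and $\int_{C_n}|\nabla f_n|\le\ell_n$, where $0<\ell_n\to0$. On $C_n$ the map $f_n$ stays within $\ell_n$ of a point $p_n\in M$.

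On a collar of width $\ell_n$, interpolate radially between $f_n|_{C_n}$ and $p_n$, and project to $M$. Continue by the constant $p_n$. This has energy $O(\ell_n)$.

To make the junction smooth, interpolate between this map and $f_n$ on a thinner collar of width $h$, and project again. The two maps differ there by $O_n(h)$, so the additional energy is $O_n(h)$. Cut off $g_n$ inside the part of this collar where $f_n$ is unchanged. Finally take $h=h_n$ small enough. ∎

## 3. The channel for small energy

**Lemma 3.1.** *For $a,\eta>0$ there is $C_{a,\eta}$ such that every free wave $V$ of finite energy satisfies*
$$\sup_{t\ge1}\int_{u>a}|\partial V(t)|^2\le\eta\|\partial V(1)\|_2^2+C_{a,\eta}\int\mathsf d[V](1).$$

*Proof.* Otherwise there are $V_n$ with $\|\partial V_n(1)\|_2=1$ and $\int\mathsf d[V_n](1)\to0$ for which the left side exceeds $\eta$. The initial energy concentrates on the unit circle, so $\partial V_n(1)\to0$ in $L^{4/3}_{\rm loc}$. After subtracting constants, $V_n(1)\to0$ in $L^2(r<2)$ by the Sobolev–Poincaré inequality.

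Fix $\sigma\in(0,1)$. Multiplying by a cutoff changes the data by $o(1)$ in energy norm, so we may assume they are supported in $\{r\le1+\sigma\}$. By Sobolev embedding they then tend to $0$ in $\dot H^{1/2}\times\dot H^{-1/2}$. This norm is conserved, so $\sup_t|\int V_n\cdot\partial_tV_n|\to0$.

For a free wave in two dimensions,
$$\frac d{dt}\int\partial_tV\cdot(x\cdot\nabla V)=-\int|\partial_tV|^2,\qquad\frac d{dt}\int V\cdot\partial_tV=\int\big(|\partial_tV|^2-|\nabla V|^2\big).$$
Hence
$$\int\Big((u+\sigma)\mathsf e+\frac r2\,\mathsf q+\frac12V\cdot\partial_tV\Big)dx\quad\text{is conserved.}\tag{3.1}$$
For $V_n$ its value is $\sigma/2+o(1)$, and $u+\sigma\ge0$ on the support. Thus $a\int_{u>a}|\partial V_n(t)|^2\le\sigma+o(1)$ uniformly in $t\ge1$. This is a contradiction for small $\sigma$. ∎

Applying (3.1) to smooth compactly supported data and using density, we also obtain
$$\lim_{R\to\infty}\limsup_{t\to\infty}\|\partial V(t)\|_{L^2(u>R)}=0\tag{3.2}$$
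for every free wave of finite energy.

The next lemma is a version of [DJKM2, Theorem 1.1] for general targets.

**Lemma 3.2.** *For $a,\eta>0$ there is $\epsilon_1(a,\eta)>0$ with the following property. If $\psi_n$ are classical wave maps with energies $\epsilon_n^2\le\epsilon_1^2$ and $\int\mathsf d[\psi_n](1)\to0$, then*
$$\sup_{t\ge1}\int_{u>a}\mathsf e[\psi_n](t)\le\eta\epsilon_n^2+o(1).$$

*Proof.* Drop the index $n$, fix $t\ge1$, and use (A) on $[1,t]$. Let $V_k$ be the free wave with the same data at time $1$ as $U_kP_k\psi$. By (A) and (2.1),
$$\|\partial V_k-U_k\,\partial P_k\psi\|_{L^\infty L^2}\lesssim\epsilon c_k.\tag{3.3}$$
Replacing $\theta$ by $x/\max(1,r)$ shows that $\mathsf d(1)\approx|A\,\partial\psi(1)|^2$, where $A(x)$ is a bounded Lipschitz matrix. It acts on the derivative index, so it commutes with $U_k$.

Let $\chi(x)$ equal $1$ on $\{u\ge a\}$ and $0$ on $\{u\le a/2\}$, with Lipschitz constant $2/a$. The commutator of a Lipschitz function with a smooth projection to frequency $2^k$ has norm $O(2^{-k})$ on $L^2$. So for any $k_0$,
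$$\|\chi\partial\psi(t)\|_2^2\lesssim\sum_{k<k_0}\|P_k\partial\psi(t)\|_2^2+\sum_{k\ge k_0}\|\chi P_k\partial\psi(t)\|_2^2+C_a4^{-k_0}\epsilon^2,$$
$$\sum_{k\ge k_0}\|AP_k\partial\psi(1)\|_2^2\lesssim\int\mathsf d(1)+4^{-k_0}\epsilon^2 .$$

By (3.3) and conservation of the energy of $V_k$, we have $\|P_k\partial\psi(t)\|_2\lesssim\|P_k\partial\psi(1)\|_2+\epsilon c_k$. Since $\partial\psi_n(1)\to0$ in $L^1+L^2$, the sum over $k<k_0$ is $O(\epsilon^4)+o(1)$.

For $k\ge k_0$, (3.3) and Lemma 3.1 give, for any $\eta'>0$,
$$\|\chi P_k\partial\psi(t)\|_2^2\lesssim\eta'c_k^2+C_{a,\eta'}\big(\|AP_k\partial\psi(1)\|_2^2+\epsilon^2c_k^2\big).$$
Altogether, uniformly in $t$,
$$\|\chi\partial\psi(t)\|_2^2\lesssim\big(\eta'+C_{a,\eta'}(\epsilon^2+4^{-k_0})\big)\epsilon^2+o(1).$$
Choose first $\eta'$, and then $\epsilon_1$ and $k_0$. ∎

## 4. Proof of Theorem 3

Let $\phi_n,T_n$ satisfy the hypotheses with $\delta_n\to0$. We must show that $F_a[1,T_n]\to0$.

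**Step 1: the exterior.** Apply Lemma 2.1 on $\{5/4<r<3/2\}$ and, after scaling, on $\{3T_n<r<4T_n\}$. This gives a global classical wave map $\tilde\phi_n$ of energy $o(1)$ whose data agree with those of $\phi_n$ near $\{3/2\le r\le3T_n\}$. By finite speed of propagation, the two maps agree near $\{u=-1/2,\ 1\le t\le T_n\}$.

Redefine $\phi_n$ to be $\tilde\phi_n$ on
$$W=\{r\ge3/2+|t-1|,\ t\in\mathbb R\}.$$
This does not change $F_a$. Now $\phi_n$ is a smooth wave map on $([1,T_n]\times\mathbb R^2)\cup W$. It satisfies $\int_{u\le b}\mathsf d(1)\to0$, and $E(t;u\le b)\le\mathcal E+o(1)$ for $1\le t\le T_n$.

**Step 2: bounded times.** We claim that for each fixed $\tau$,
$$\sup_{1\le t\le\min(\tau,T_n)}\int_{u\le b}\mathsf d(t)\,dx\to0.\tag{4.1}$$
Fix $h\in(0,1)$. The energy in $\{u\le-h/2\}$ and the flux $F_{-h/2}$ are bounded by the initial energy in that region, which is $o(1)$. Apply (2.2) on $\{-h/2\le u\le b\}$. The initial energy concentrates at $u=0$ and $\int\mathsf q(1)\to0$, so the right side is at most $Ch^{1/2}\mathcal E+o(1)$.

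In this region $w_h\ge1$ and $w_h^{-1}\gtrsim_\tau|u|^{1/2}$. Hence $\mathsf d\lesssim_\tau\mathsf m_h$, uniformly in $h$. Letting $h\to0$ proves (4.1).

Let $\chi(u)$ equal $1$ for $u\le0$, equal $0$ for $u\ge a$, and be linear in between. For $t\le\min(\tau,T_n)$,
$$F_a[1,t]\le\int\chi\,\mathsf e(1)-\int\chi\,\mathsf e(t)+o(1)=\frac1{2a}\int_1^t\!\!\int_{0<u<a}\mathsf q+o(1)=o(1).\tag{4.2}$$
We may therefore assume $T_n\to\infty$.

**Step 3: boosted slices.** Fix $y\ge1$. Put $\beta=\tanh y$ and $\tau=5/(1-\beta)$. Since $1-\beta\ge e^{-2y}$, we have $\tau\le5e^{2y}$. Below, $C$ is an absolute constant, and $o(1)$ refers to $n\to\infty$ with $y$ fixed.

Choose $\lceil\pi e^y\rceil$ equally spaced unit vectors $\omega_j$. For $\omega=\omega_j$, define
$$t'=t\cosh y-(x\cdot\omega)\sinh y,\qquad x'\cdot\omega=(x\cdot\omega)\cosh y-t\sinh y,\qquad x'\cdot\omega^\perp=x\cdot\omega^\perp .$$
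Primes denote quantities computed in this frame. Consider the slices
$$\Sigma_s=\{t'=s\cosh y\}=\{t=s+\beta x\cdot\omega\},\qquad3\le s\le4 .$$
A point on or above $\Sigma_s$ has $t+r\ge3$, so it lies in $W$ if $t\le1$. On $\Sigma_s\cap\{u\ge-1\}$ we have $1<t\le\tau$. The rest of $\Sigma_s$ lies in $W$ and carries primed energy at most $e^yE(\tilde\phi_n)=o(1)$. Thus, for large $n$, the map $\phi_n$ is defined near $\Sigma_s$ and at all points above $\Sigma_s$ with $t\le T_n$.

On the compact set $Z=\bigcup_s\Sigma_s\cap\{-1\le u\le b\}$ we have
$$d\phi_n=\frac{\partial_t\phi_n}t\,(t\,dt-x\cdot dx)+O(\mathsf d^{1/2}).$$
The form $t\,dt-x\cdot dx$ and the function $t^2-r^2$ are Lorentz invariant. Hence $|u'|\approx_y|u|$ on $Z$, and
$$\mathsf d'\le C_y\mathsf d,\qquad\mathsf e'\le C(t'/t)^2\,\mathsf e+C_y\mathsf d .\tag{4.3}$$

Let $\mathcal K=\{|x'+t'\omega|\ge t'/8\}$. At points of $\mathcal K\cap Z$ with $u=0$ we have $t'+x'\cdot\omega\ge t'/128$. At such points,
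$$t=t'\cosh y+(x'\cdot\omega)\sinh y\ge\frac{\sinh y}{128}\,t',\qquad|\theta-\omega|^2=\frac{2e^{-y}(t'-x'\cdot\omega)}t\le Ce^{-2y}.$$
By compactness, the bounds $t'/t\le Ce^{-y}$ and $|\theta-\omega|\le Ce^{-y}$ persist on $\mathcal K\cap Z\cap\{|u|\le\sigma_y\}$ for some $\sigma_y>0$. Where $|u|\ge\sigma_y$ we have $\mathsf e'\le C_y\mathsf d$. So on $\mathcal K\cap Z$,
$$\mathsf e'\le Ce^{-2y}\,\mathsf e\,\mathbf 1_{\{|\theta-\omega|\le Ce^{-y}\}}+C_y\mathsf d .$$

Let $E_j'(s)$ be the primed energy on $\Sigma_s\cap\mathcal K\cap\{u\le b\}$ for $\omega=\omega_j$. We have $dx\,dt=\cosh y\,dx'\,ds$, and the sectors $\{|\theta-\omega_j|\le Ce^{-y}\}$ have bounded overlap. By (4.1),
$$\int_3^4\sum_jE'_j(s)\,ds\le Ce^{-3y}\int_1^\tau E(t;u\le b)\,dt+o(1)\le Ce^{-y}\mathcal E+o(1).$$
By Chebyshev's inequality, (4.1) and (4.3), we can choose $s=s_n\in[3,4]$ with two properties. First, for large $n$,
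$$\sum_jE_j'(s)\le Ce^{-y}\mathcal E.\tag{4.4}$$
Second, for each $j$, we have $\int\mathsf e'=O_y(1)$ and $\int\mathsf d'=o(1)$ on $\Sigma_s\cap\{u\le b\}$.

**Step 4: small-energy solutions.** Dilate the primed coordinates so that $\Sigma_s$ becomes $\{t'=1\}$. This preserves energies and fluxes. The set $\{u\ge c\}$ is now the forward cone with vertex $\frac cs(1,-\beta\omega)$. It meets $\{t'=1\}$ in the disc $D_c$ with centre $-\frac cs\beta\omega$ and radius $1-\frac cs$. The disc $D_b$ lies inside $D_a$, at a distance from its boundary that is bounded below independently of $n$.

Outside $D_b$, the primed energy is bounded and concentrates on the unit circle. So Lemma 2.1 applies twice. First replace the data in a disc lying between $D_b$ and $D_a$. Then replace them in a disc centred at $-\omega$ with radius between $1/8$ and $1/4$.

The resulting classical data have defect $o(1)$ and energy $\epsilon_{n,j}^2\le E'_j(s)+o(1)$. Given $\eta>0$, take $y$ so large that the right side of (4.4) is less than $\frac12\epsilon_1(a/10,\eta)^2$. Then these data have global solutions $\psi_{n,j}$, and Lemma 3.2 gives
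$$\sup_{t'\ge1}\int_{u'>a/10}\mathsf e'[\psi_{n,j}](t')\le\eta\,\epsilon_{n,j}^2+o(1).\tag{4.5}$$

**Step 5: the flux.** Put
$$\Gamma_j=\{u=a,\ \tau\le t\le T_n,\ |\theta-\omega_j|\le e^{-y}\}.$$
These sets cover $\{u=a,\ \tau\le t\le T_n\}$, and each lies above its slice $\Sigma_s$. On $\Gamma_j$ we have $\theta\cdot\omega\ge1-\frac12e^{-2y}\ge\beta$. With $\alpha=a/s\le1/3$, each point of $\Gamma_j$ therefore has the form
$$(t',x')=(\alpha+\sigma,\,-\alpha\beta\omega+\sigma\vartheta),\qquad\sigma\ge1-\alpha,\quad|\vartheta|=1,\quad\vartheta\cdot\omega\ge0 .$$

The backward light cone of this point meets $\{t'=1\}$ within the half-plane $\{(x'+\alpha\beta\omega)\cdot\vartheta\ge1-\alpha\}$. This half-plane misses the interior of $D_a$. It also misses $B(-\omega,1/4)$, because on it $x'\cdot\vartheta\ge1-2\alpha\ge1/3$. So the data were not changed there. By uniqueness, $\phi_n=\psi_{n,j}$ on $\Gamma_j$.

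On $\Gamma_j$ we also have $|x'|^2\le\sigma^2+\alpha^2\le(\sigma+\alpha/2)^2$, so $u'\ge\alpha/2>a/10$. Thus $\Gamma_j$ lies in the lateral boundary of $\{u\ge a\}\cap\{u'\ge a/10\}$. This set is an intersection of forward cones, so the energy flux through its lateral boundary is everywhere inward. By the energy identity and (4.5), the primed flux through $\Gamma_j$ is at most $\eta\epsilon_{n,j}^2+o(1)$.

Before the dilation, the vector $e^y\partial_{t'}-\partial_t$ is future-directed and null. Since $\mathbf T\ge0$ on pairs of future causal vectors, the original flux is at most $e^y$ times the primed flux. By (4.2) and (4.4),
$$F_a[1,T_n]\le e^y\eta\sum_j\epsilon_{n,j}^2+o(1)\le C\eta\,\mathcal E+o(1).$$
Since $\eta$ is arbitrary, Theorem 3 follows. ∎

## 5. Proof of Theorem 1

We normalize as follows.

- **Blow-up case.** Move a singular point to the origin, reverse time and rescale, so that $\phi$ is smooth on $(0,1]\times\mathbb R^2$. Then $F(t):=F_0[0,t]\to0$ as $t\to0$. All sequences of times tend to $0$.
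- **Global case.** Translate and rescale so that $\phi$ is defined for $t\ge1$ and is constant for $r\ge t$. Put $F=0$. All sequences of times tend to $\infty$.

Inequality (2.2), started at time $h$, gives
$$\int_{u\ge0}\mathsf m_h(t)+\int_h^t\!\!\int_{u\ge0}\frac{|X_h\phi|^2}{\rho_h}\lesssim E(\phi)+(t/h)^{1/2}F(t).\tag{5.1}$$
Given a sequence $s_n$, put $\phi_n=\phi(s_n\,\cdot)$. Call $s_n$ *self-similar* if $X_0\phi_n\to0$ in $L^2_{\rm loc}(\{r<t\})$. In the global case, (5.1) with $h=1$ shows that every sequence is self-similar. In the blow-up case we use the pigeonhole argument of [ST2].

**Lemma 5.1.** *For large $\Lambda$ one can choose $s(t,\Lambda)\in[t/\Lambda,t/2]$ with the following property. If $t_n\to0$, $\Lambda_n\to\infty$ and $\Lambda_nF(t_n)\to0$, then $s(t_n,\Lambda_n)$ is self-similar and is $o(t_n)$.*

*Proof.* Use (5.1) with $h=t/\Lambda^2$. Divide $[t/\Lambda,t]$ into $\lfloor\sqrt{\log\Lambda}\rfloor$ intervals of equal logarithmic length. Let $s$ be the geometric midpoint of one on which the space-time integral is smallest. Along the sequence, this integral and $h/s$ tend to $0$, while the logarithmic length tends to infinity. ∎

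The next lemma is essentially [G, §3.1]. We prove it for general $M$.

**Lemma 5.2.** *Every self-similar sequence has a subsequence with the following properties. There are finitely many distinct $v_i$ with $|v_i|<1$, and numbers $E_i\ge\epsilon_*$, such that for each $t>0$,*
$$\mathsf e[\phi_n](t)\rightharpoonup\sum_iE_i\delta_{tv_i},\qquad\mathsf p[\phi_n](t)\rightharpoonup\sum_iE_iv_i\delta_{tv_i}\qquad\text{on }\{r<t\}.\tag{5.2}$$
*For small $b>0$, the limit $E_{\rm sh}=\lim\int_{1-b\le r\le1}\mathsf e[\phi_n](1)$ exists and is independent of $b$, and*
$$\int_{1-b\le r\le1}\mathsf d[\phi_n](1)\to0.\tag{5.3}$$

*Proof.* By $\partial_t\mathsf e+\operatorname{div}\mathsf p=0$ and Arzelà–Ascoli, we may assume that $\mathsf e[\phi_n](t)\rightharpoonup\mu_t$ for all $t$, with $\mu_t$ weakly continuous in $t$.

On compact subsets of the open cone, $\partial^\alpha\phi_n\cdot\partial_\alpha\phi_n+2|X_0\phi_n|^2$ is comparable to $\mathsf e$. So a weak limit $\nu$ of $\partial^\alpha\phi_n\cdot\partial_\alpha\phi_n$ is locally comparable to $\mu_t\,dt$. Passing to the limit in the divergence identity for $\mathbf T(\cdot,X_0)$ gives $\operatorname{div}(\nu X_0)=0$. Thus $\nu=d\rho_0\otimes\varsigma$ for a measure $\varsigma$ on the set of timelike rays from the origin.

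If $\mu_t(\{x\})>0$, finite speed of propagation gives $\nu(B_\ell(t,x))\gtrsim\ell$ for small $\ell$. So the ray through $(t,x)$ is an atom of $\varsigma$. If $\mu_t(\{x\})<\epsilon_*$, then (B2) shows that $\nu$ is absolutely continuous near $(t,x)$. So that ray is not an atom. Consequently there are finitely many atomic rays $x=tv_i$, each carrying energy at least $\epsilon_*$ at all times.

Off these rays, (B2) gives a subsequence converging strongly in $H^1_{\rm loc}$ to a weak wave map annihilated by $X_0$. This is a weakly harmonic map of locally finite energy on the hyperbolic plane minus finitely many points. Points have zero capacity, so by (D) the map is smooth across them. By (B3) it is constant. Hence $\mu_t$ is supported on the rays.

Let $\chi$ be a cutoff equal to $1$ near $v_i$ and supported close to it. Conservation of energy and momentum shows that $\int\chi(x/t)\mathsf e$ and $\int\chi(x/t)\mathsf p$ are asymptotically independent of $t$. It also gives $\frac d{dt}\int x\chi(x/t)\mathsf e=\int\chi(x/t)\mathsf p+o(1)$. This proves (5.2).

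Finally, (5.1) for $\phi_n$ with $h$ fixed gives
$$\limsup_n\int_{1-h\le r\le1}\mathsf q(1)\lesssim h^{1/2}E(\phi).$$
Together with (5.2), this proves (5.3) for $b<1-\max|v_i|$. A further subsequence gives $E_{\rm sh}$. ∎

Given such a subsequence, we fix such a $b$ and put $a=b/2$.

### The blow-up case

The energy $E(t;r<t)$ decreases to a limit as $t\downarrow0$. For $t\le t_1$ we also have $E(t;r<t+R)\le E(t_1;r<t_1+R)$. Letting $R\to0$ and then $t_1\to0$ gives
$$E(t;\,t<r<t+R)\to0\qquad\text{as }(t,R)\to(0,0).\tag{5.4}$$

*We first show that $E_{\rm sh}=0$ in Lemma 5.2.* Since $\phi$ is smooth at positive times, we can choose $R_n\to0$ so slowly that $R_n>s_n$ and $E(R_n;0<u<s_n)\to0$. By (5.3) and (5.4), Theorem 3 applies to $\phi_n$ with $T=R_n/s_n$. It gives $F_{as_n}[s_n,R_n]\to0$. Hence
$$o(1)=E(R_n;0<u<as_n)\ge E(s_n;0<u<as_n)-F_{as_n}[s_n,R_n]=E_{\rm sh}+o(1).$$

*We now pass to all times.* Suppose that $t_n\to0$, $\gamma_n\uparrow1$ and $E(t_n;\gamma_nt_n<r<t_n)\ge\eta>0$. Choose $\Lambda_n\to\infty$ with $\Lambda_n(F(t_n)+1-\gamma_n)\to0$, and let $s_n=s(t_n,\Lambda_n)$. Then $a_n:=(1-\gamma_n)t_n$ is $o(s_n)$. The energy identity on $\{0\le u\le a_n\}$ gives
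$$E(s_n;0<u<a_n)\ge\eta-F(t_n).$$
So $E_{\rm sh}\ge\eta$ along a subsequence of $s_n$, a contradiction.

Together with (5.4) and the smooth convergence away from the singular points, this proves Theorem 1(a).

### The global case

*Construction of $V$.* Fix a sequence as in Lemma 5.2. Apply Lemma 2.1 on $\{1-b<r<1-a\}$ to replace the inner part of the data of $\phi_n$ at time $1$. The resulting solution $\psi_n$ equals $\phi_n$ on $\{u\le a\}$.

By Theorem 3, the energy of $\psi_n$ in $\{u>a/2\}$ is at most $\eta_n$ throughout its forward lifespan, where $0<\eta_n\to0$. By (B1), for large $n$ there is no singular point with $u>a/2$. There is none with $u<a$, since $\phi_n$ is smooth. So $\psi_n$ is global.

We claim that
$$\limsup_{t\to\infty}\sup_k\|P_k\psi_n(t)\|_\infty\lesssim_{E(\phi)}\eta_n^{1/4}.\tag{5.5}$$
Fix $n$, and choose $(t_m,x_m,k_m)$ realizing the left side. Let $f$ be a weak $H^1_{\rm loc}$ limit of $\psi_n(t_m,x_m+2^{-k_m}\cdot)$. The left side then equals $|P_0f(0)|$. By (5.1) applied to $\psi_n$, we have $\int_{0\le u\le1}\mathsf q(t)\to0$. After passing to a subsequence, there are two cases.

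- If $2^{k_m}|x_m|\to\infty$, the rescaled angular direction converges locally uniformly to a constant direction, say that of $x_2$. Since $\mathsf q$ controls the angular derivative, $\|\partial_2f\|_2^2\le2\eta_n$.
- If $2^{k_m}|x_m|$ is bounded, the rescaled shell $\{0\le u\le1\}$ meets each fixed ball in a set of measure $o(1)$. So $\|\nabla f\|_2^2\le2\eta_n$.

Cauchy–Schwarz in frequency gives, for $0<\kappa\le1$,
$$|P_0f(0)|\lesssim\kappa^{1/2}\|\partial_1f\|_2+\kappa^{-1/2}\|\partial_2f\|_2 .$$
Taking $\kappa=\eta_n^{1/2}$ proves (5.5).

By (C), $\psi_n$ scatters for large $n$. Undoing the scaling, we obtain free waves $V_n$ of bounded energy with $\|\partial(\phi-V_n)(t)\|_{L^2(u<as_n)}\to0$ as $t\to\infty$. For each $R$, the free waves $V$ satisfying
$$\lim_{t\to\infty}\|\partial(\phi-V)(t)\|_{L^2(u<R)}=0\tag{5.6}$$
form a closed convex set in the energy space. It contains $V_n$ for large $n$. Hence a weak limit $V$ of the $V_n$ satisfies (5.6) for every $R$.

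*The intermediate region.* Let $G(R)=\lim_{t\to\infty}E(t;u<R)$. This limit exists by monotonicity and is nondecreasing in $R$.

Take any $s_n\to\infty$ and $\gamma_n\uparrow1$, and pass to a subsequence as in Lemma 5.2. Theorem 3 gives $G(as_n)\ge E_{\rm sh}-o(1)$, so $G(\infty)\ge E_{\rm sh}$. Therefore
$$\limsup_nE(s_n;\,\gamma_ns_n<r<s_n-R)\le E_{\rm sh}-G(R)\le G(\infty)-G(R).$$
The right side tends to $0$ as $R\to\infty$. With (3.2) and (5.6), this proves Theorem 1(b). ∎

## 6. Bubbling at almost every time

From now on $M$ is homogeneous. Choose Killing fields $K_l$ spanning every tangent space. Choose smooth tangent fields $Y_l$ such that $\xi=\sum_l(K_l\cdot\xi)Y_l$ for all tangent vectors $\xi$. Suppressing $l$, put
$$J_\alpha[\phi]=K(\phi)\cdot\partial_\alpha\phi,\qquad J=(J_1,J_2).$$
Wave maps satisfy $\partial^\alpha J_\alpha=0$, and a map $f\in H^1_{\rm loc}(\mathbb R^2,M)$ is weakly harmonic exactly when $\operatorname{div}J[f]=0$; see [H]. The use of these currents for energy quantization goes back to [LR, G]. The first lemma follows the method of Brezis and Coron [BC].

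**Lemma 6.1.** *Let $f_n:\mathbb R^2\to M$ have bounded energy, and suppose $\operatorname{div}J[f_n]\to0$ in $\dot H^{-1}$. Along a subsequence there are finitely many nonconstant harmonic maps $H_j$, and parameters satisfying (1.1), such that $f_n(x_{j,n}+\lambda_{j,n}\cdot)\to H_j$ almost everywhere and*
$$\nabla f_n=\sum_j\nabla H_{j,n}+o_{L^2}(1),\qquad H_{j,n}=H_j\big((\cdot-x_{j,n})/\lambda_{j,n}\big).$$

*Proof.* Write $\{f,g\}=\partial_1f\,\partial_2g-\partial_2f\,\partial_1g$ and $\|f\|_*=\sup_k\|P_kf\|_\infty$. We use the refined Wente inequality
$$\|\{f,g\}\|_{\dot H^{-1}}\lesssim\|f\|_*^{1/3}\|\nabla f\|_2^{2/3}\|\nabla g\|_2.\tag{6.1}$$
To prove it, note that the form $\int h\{f,g\}$ is alternating. On dyadic pieces with frequencies $k_1\le k_2\le k_3$ it vanishes unless $k_3=k_2+O(1)$. Placing the derivatives on the two lowest frequencies bounds it by
$$C\,2^{(k_1-k_3)/3}\prod_i\big(2^{2k_i/3}\|\cdot\|_3\big).$$
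Sum by Hölder's inequality, using $\sum_k4^k\|P_kf\|_3^3\lesssim\|f\|_*\|\nabla f\|_2^2$ and $\|f\|_*\lesssim\|\nabla f\|_2$.

Let $\Phi(p)=(p,K(p))$. We extract profiles inductively, with remainder $R_n=\Phi(f_n)-\sum_j\Phi(H_{j,n})$. If $\|R_n\|_*\not\to0$, there is a rescaling in which $\nabla R_n$ has a nonzero weak limit. This rescaling satisfies (1.1) relative to the earlier ones, because in those $\nabla R_n\rightharpoonup0$. The limit is therefore $\nabla\Phi(H)$, where $H$ is the limit of the rescaled $f_n$. The map $H$ is nonconstant and satisfies $\operatorname{div}J[H]=0$, so it is harmonic. By orthogonality and the energy gap in (D), the process stops after finitely many steps, with $\|R_n\|_*\to0$.

The curl of $J[f]$ is a sum of Jacobians of components of $\Phi(f)$. Expand it for $f=f_n$. The terms containing $R_n$ tend to $0$ in $\dot H^{-1}$ by (6.1).

So do the terms containing two different profiles. Indeed, by (6.1) we may replace the profiles by functions in $C_c^\infty$. If $A_n,B_n$ are their rescalings and $A_n$ has the smaller scale, then $\|\{A_n,B_n\}\|_{\dot H^{-1}}\le\|A_n\nabla B_n\|_2\to0$ by (1.1).

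Thus both the curl and the divergence of $J[f_n]-\sum_jJ[H_{j,n}]$ tend to $0$ in $\dot H^{-1}$. So this field tends to $0$ in $L^2$. Multiply by $Y(f_n)$. By dominated convergence, $(Y(f_n)-Y(H_{j,n}))J[H_{j,n}]\to0$ in $L^2$, and the lemma follows. ∎

**Lemma 6.2.** *For $w=(f,g)\in C_c^\infty(\mathbb R^{1+2})$ and $i=1,2$,*
$$\|\partial_tf\,\partial_ig-\partial_if\,\partial_tg\|_{\dot H^{-1}(\mathbb R^3)}\lesssim\|\partial_tw\|_2^{1/2}\|\partial w\|_2^{1/2}\,B,\qquad B=\|\partial w\|_{L^\infty_tL^2_x}.$$

*Proof.* Let $w_j$ be the space-time Littlewood–Paley pieces of $w$. We use Bernstein's inequality in $x$ only.

The low-high interactions with output frequency $2^k$ have $\dot H^{-1}$ norm at most $CB\sum_{j\le k+O(1)}2^{j-k}\|\partial_tw_j\|_2$. The $\ell^2$ norm of this in $k$ is $O(B\|\partial_tw\|_2)$.

Consider a high-high interaction with inputs at frequency about $2^j$ and output at frequency $2^k\lesssim2^j$. Estimating the Jacobian in $L^2_tL^1_x$ bounds its $\dot H^{-1}$ norm by $CB\sum_{j'=j+O(1)}\|\partial_tw_{j'}\|_2$. Writing the Jacobian as a divergence bounds it instead by $CB2^{k-j}\|\partial w_j\|_2$. Take the geometric mean, and sum using Young's inequality and Cauchy–Schwarz. ∎

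We keep the normalization of §5. With $\phi^s=\phi(s\,\cdot)$ and $\zeta=(1-|x|^2)_+$, define the bounded continuous function
$$D(s)=\|\zeta\,(\partial_t+x\cdot\nabla)\phi^s(1)\|_2+\big\|\operatorname{div}\big(\zeta\,(I-x\otimes x)J[\phi^s](1)\big)\big\|_{\dot H^{-1}}.$$

**Proposition 6.3.** *Let $s_n$ satisfy the conclusions of Lemma 5.2.*

*(a) Suppose $D(s_n)\to0$. Then along a subsequence $\partial\phi_n(1)$ is a finite sum of derivatives of rescaled solitons, up to $o(1)$ in $L^2_{\rm loc}(r<1)$. The parameters satisfy (1.1). Each soliton concentrates at some $v_i$ and has velocity $v_i$.*

*(b) Along a subsequence, $D(ts_n)\to0$ for almost every $t\in[1,2]$.*

*(c) Each $E_i\sqrt{1-|v_i|^2}$ is a finite sum of energies of harmonic spheres.*

*Proof.* Let $\chi_i$ be cutoffs with disjoint supports in the unit disc, equal to $1$ near $v_i$. Then $D(s_n)\to0$ if and only if, for each $i$,
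$$\chi_i(\partial_t+v_i\cdot\nabla)\phi_n(1)\to0\ \text{ in }L^2,\qquad\operatorname{div}\big(\chi_ig_{v_i}J[\phi_n](1)\big)\to0\ \text{ in }\dot H^{-1}.\tag{6.2}$$
Indeed, (5.2) allows us to localize and to freeze the coefficients at the $v_i$, with error $o_{L^2}(1)$. The localized fields have disjoint compact supports and tend weakly to $0$. The projection onto gradients has a smooth kernel off the diagonal, so their divergences are asymptotically orthogonal in $\dot H^{-1}$. By (5.2), the condition does not depend on the choice of cutoffs.

(a) Use Lemma 2.1 to replace $\phi_n(1)$ outside a small disc around $v_i$. After the change of variables $x=v_i+g_{v_i}^{1/2}z$, the second condition in (6.2) gives the hypothesis of Lemma 6.1. This decomposes $\nabla\phi_n(1)$ near $v_i$, and (5.2) forces the profiles to concentrate at $v_i$. The first condition in (6.2) gives the time derivative.

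(b) Fix $v=v_i$. Put $\psi_n(t,x)=\phi_n(t,x+tv)$ on a thin cylinder $O=(\frac12,3)\times B(0,r_0)$. By self-similarity and (5.2),
$$\partial_t\psi_n\to0\ \text{ in }L^2(O),\qquad\partial\psi_n\to0\ \text{ in }L^1(O).$$
By Poincaré's inequality and boundedness, $\Phi(\psi_n)$ minus its mean tends to $0$ in $L^2(O)$. Apply Lemma 6.2 to cutoffs of this function. With $J_\alpha=J_\alpha[\psi_n]$ and $k=1,2$, we obtain
$$\partial_tJ_k-\partial_kJ_0=\partial_t\big(K(\psi_n)\big)\cdot\partial_k\psi_n-\partial_k\big(K(\psi_n)\big)\cdot\partial_t\psi_n\to0\quad\text{in }H^{-1}_{\rm loc}(O).$$
Since $J_0\to0$ in $L^2$, it follows that $\partial_tJ\to0$ in $H^{-1}_{\rm loc}$. In the present coordinates the conservation law reads
$$\operatorname{div}(g_vJ)=(\partial_t-v\cdot\nabla)J_0-v\cdot\partial_tJ .$$
So $\operatorname{div}(g_vJ)\to0$ in $H^{-1}_{\rm loc}$ as well.

Let $\tilde J=\chi J$, where $\chi\in C_c^\infty(O)$ equals $1$ near $[1,2]\times\{0\}$. Since $J\rightharpoonup0$ in $L^2$, the three quantities $\tilde J$, $\partial_t\tilde J$ and $\operatorname{div}(g_v\tilde J)$ tend to $0$ in $H^{-1}(\mathbb R^3)$. The space-time Fourier transform $\hat J(\tau,\xi)$ of $\tilde J$ satisfies
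$$\frac{|\xi\cdot g_v\hat J|}{|\xi|}\le\frac{(1+|\tau|)|\hat J|+|\xi\cdot g_v\hat J|}{1+|\tau|+|\xi|}.$$
Hence $\operatorname{div}(g_v\tilde J)\to0$ in $L^2_t\dot H^{-1}_x$. Along a subsequence, (6.2) therefore holds for the sequence $ts_n$ for almost every $t\in[1,2]$.

(c) Apply (a) to a sequence $ts_n$ given by (b), which has the same $v_i$ and $E_i$. By (1.1), the energies of the solitons at $v_i$ add up to $E_i$. ∎

## 7. Proof of Theorem 2

**Step 1: every sequence is self-similar.** Only the blow-up case remains. Put
$$\mathfrak m(t)=\int_{r<t}\sqrt{1-r^2/t^2}\;\mathsf e(t)\,dx .$$
By Proposition 6.3(c) and (D), all limit points of $\mathfrak m$ along self-similar sequences lie in a fixed countable set.

Starting from a small $\tau_0$, define
$$\Lambda_j=(F(\tau_j)+\tau_j)^{-1/2},\qquad\tau_{j+1}=s(\tau_j,\Lambda_j).$$
By Lemma 5.1, the sequence $\tau_j$ is self-similar and $\tau_{j+1}/\tau_j\to0$.

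Fix $\kappa\in(0,1)$. Apply (2.2) on $\{u\ge0\}$ between the times $\tau_{j+1}$ and $\tau_j$, with $h=\kappa\tau_{j+1}$. The flux term is $O((\Lambda_j/\kappa)^{1/2}F(\tau_j))=o(1)$.

Along any subsequence as in Lemma 5.2 we have $E_{\rm sh}=0$. So by (5.2),
$$\int\mathsf m_h(\tau_{j+1})\to\sum_iE_i\frac{1+\kappa-|v_i|^2}{\sqrt{(1+\kappa)^2-|v_i|^2}}\le\lim\mathfrak m(\tau_{j+1})+\kappa^{1/2}E(\phi).$$
At the other end $h/\tau_j\to0$. There (5.2) and $\mathsf m_h\ge0$ give $\int\mathsf m_h(\tau_j)\ge\mathfrak m(\tau_j)-o(1)$.

Now let $\kappa=\kappa_j\to0$ slowly, and put $h_j=\kappa_j\tau_{j+1}$. We obtain
$$\mathfrak m(\tau_j)+I_j\le\mathfrak m(\tau_{j+1})+o(1),\qquad I_j=\int_{\tau_{j+1}}^{\tau_j}\!\int_{r<t}\frac{|X_{h_j}\phi|^2}{\rho_{h_j}} .$$
So the downward steps of the bounded sequence $\mathfrak m(\tau_j)$ tend to $0$. Every number between its lower and upper limits is then a limit point. By countability the sequence converges, and hence $I_j\to0$.

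Let $s_n\to0$ and fix $L>1$. For large $n$, the window $[s_n/L,Ls_n]$ meets at most two of the intervals $[\tau_{j+1},\tau_j]$, and for those $h_j\le\kappa_jLs_n=o(s_n)$. Therefore $s_n$ is self-similar.

**Step 2: the set $\mathcal G$.** By Step 1, Proposition 6.3(b) and dominated convergence, the average $\delta_k$ of $D$ over $[2^k,2^{k+1}]$ tends to $0$. Here $k\to-\infty$ in the blow-up case and $k\to+\infty$ in the global case.

In each dyadic interval keep the times where $D\le\delta_k^{1/2}$. By Chebyshev's inequality, this gives a set of density one along which $D\to0$. Return to the original time variable, and intersect these sets if there are several singular points. Call the result $\mathcal G$.

Along a sequence in $\mathcal G$, Lemma 5.2 and Proposition 6.3(a) give the soliton decomposition in $\{r\le\gamma t\}$ for every $\gamma<1$, in the normalized coordinates of each cone. The norm of $\mathcal R$ in this region tends to $0$. In the blow-up case this is because the region shrinks to a point, and in the global case it follows from (3.2).

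For $\gamma$ close to $1$, the solitons have vanishing energy outside these regions, and Theorem 1 controls $\partial\phi-\mathcal R$ there. Letting $\gamma\uparrow1$ gives the decomposition on $\mathbb R^2$. In the blow-up case, undoing the time reversal changes the sign of the velocities.

**Step 3: the target $\mathbb S^2$.** After a reflection of the target, assume $\deg\phi\ge0$. Let $\mathsf j=\phi\cdot(\partial_1\phi\times\partial_2\phi)$. Then $\mathsf e-\mathsf j\ge0$, and by hypothesis
$$\int(\mathsf e-\mathsf j)\,dx=E(\phi)-4\pi\deg\phi<8\pi .$$
It suffices to show that $D(s_n)\to0$ for every sequence as in Lemma 5.2.

Choose $t\in[1,2]$ by Proposition 6.3(b), and decompose at the times $ts_n$. A harmonic map $H:\mathbb S^2\to\mathbb S^2$ has energy $4\pi|\deg H|$. By Fatou's lemma, a soliton of negative degree would contribute at least $8\pi$ to the integral above. So all the solitons have positive degree, and
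$$\int\chi_i(x/t)\,\mathsf j[\phi_n](t)\,dx\to E_i\kappa_i,\qquad\kappa_i=\sqrt{1-|v_i|^2}.$$
The derivative $\partial_t\mathsf j$ is the divergence of a field bounded by $C\mathsf e$. By (5.2), the same limit therefore holds at time $1$.

Rotate coordinates so that $v_i$ points along the $x_1$-axis. We have the Bogomolny identity
$$\mathsf e-v_i\cdot\mathsf p-\kappa_i\mathsf j=\tfrac12|\partial_t\phi_n+v_i\cdot\nabla\phi_n|^2+\tfrac12|\partial_2\phi_n-\kappa_i\phi_n\times\partial_1\phi_n|^2 .$$
At time $1$, the integral of the left side against $\chi_i$ tends to $E_i(1-|v_i|^2-\kappa_i^2)=0$. This gives the first condition in (6.2).

With $J=\phi_n\times\nabla\phi_n$, it also gives
$$\chi_ig_{v_i}J=\kappa_i\chi_i(\partial_2\phi_n,-\partial_1\phi_n)+o_{L^2}(1).$$
The divergence of the main term is $\kappa_i\{\chi_i,\phi_n\}$. It has mean zero and fixed compact support, and it tends to $0$ in $L^2$ by (5.2). So it tends to $0$ in $\dot H^{-1}$. Thus (6.2) holds, and $D(s_n)\to0$. ∎
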